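\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Sobolev norms under smooth Gaussian potentials]{Exact growth of Sobolev norms for Schr\"odinger equations driven by smooth Gaussian potentials}
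\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the linear Schr\"odinger equation on the circle with a stationary Gaussian potential whose spectral density in time decays like $\exp(-a|\omega|^\theta)$. For $0<\theta<1$ we prove that, almost surely, the $H^s$ norm of every solution of unit mass is asymptotic to $(2s+1)^{-1/2}2^{-s}(a^{-1}\log t)^{s/\theta}$, whatever the size of the potential. In the analytic case $\theta=1$ the same law holds in probability, and the order of growth holds almost surely. We also determine the almost sure order of growth for potentials made of independent Gaussian pulses with a Gevrey profile.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\xi=(\xi_1,\ldots,\xi_d)$, $d\ge2$, be a centered stationary Gaussian process indexed by $\R$, with independent coordinates and covariance
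\[
\EE[\xi_l(t)\xi_l(t')]=\frac1{2\pi}\int_\R e^{i\omega(t-t')}S(\omega)\,d\omega .
\]
The decay of the spectral density $S$ governs the regularity of $\xi$. Stretched exponential decay gives paths in a Gevrey class, and exponential decay gives analytic paths.

We study the following equation on the circle $\T=\R/2\pi\Z$:
\begin{equation}\label{eq:main}
i\partial_tu=-\partial_x^2u+V(t,x)u,\qquad V(t,x)=\sum_{l=1}^d\xi_l(t)Q_l(x),\qquad u(0)=u_0,
\end{equation}
where $Q_1,\ldots,Q_d$ are smooth real functions. The $L^2$ norm of $u$ is conserved. The growth of $\|u(t)\|_{H^s}$ for $s>0$ measures how fast the potential moves mass to high frequencies.

Upper bounds on this growth are well developed. Bourgain \cite{Bo2} proved the bound $O(t^\ep)$ for all potentials which are bounded together with their derivatives; see also \cite{De}. It improves to a power of $\log t$ for quasi-periodic, analytic or Gevrey potentials \cite{Bo1,Wa,FZ,MR}. It is also known that randomness produces growth. This goes back to the examples with independent Gaussian pulses in \cite{Bo2}, and potentials with Gaussian amplitudes on $\T^d$ are the subject of the recent work \cite{HSS}. Nersesyan \cite{Ner} and Duca and Nersesyan \cite{DN} used control theory to show that solutions are almost surely unbounded in $H^s$ for large classes of random potentials, without a rate. For a weak Markovian forcing, which is rough in time, Erdo\u{g}an, Killip and Schlag \cite{EKS} obtained the rate $t^{s/4}$ in the mean.

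The question left open by these results is how fast the norms actually grow when the random potential is smooth in time. We know of no such model for which matching almost sure upper and lower bounds have been obtained. We answer the question under the following assumption.

\begin{hypothesis}\label{H}
\emph{(i)} We have $Q_1(x)=\cos x$ and $Q_2(x)=\sin x$.

\smallskip\noindent
\emph{(ii)} The function $S$ is strictly positive and belongs to the Schwartz class. There are $a>0$ and $\theta\in(0,1]$ such that
\[
-\log S(\omega)\sim\vp(\omega):=a|\omega|^\theta\qquad\mbox{as }|\omega|\to\infty .
\]
\end{hypothesis}

A typical example is $S(\omega)=A\exp(-a(1+\omega^2)^{\theta/2})$ with any $A>0$. The potential need not be small, and it is not Markovian. Define $N_t$ by $\vp(2N_t)=\log t$, and rescale the distribution of the mass accordingly:
\[
N_t=\frac12\Big(\frac{\log t}{a}\Big)^{1/\theta},\qquad
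m_t=\sum_{n\in\Z}|\hat u(t,n)|^2\,\delta_{n/N_t}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{H} with $\theta<1$. Almost surely, for every $s>0$ and every $u_0\in H^s(\T)$ with $\|u_0\|_{L^2}=1$, the measure $m_t$ converges weakly to the uniform law on $[-1,1]$, and
\begin{equation}\label{eq:law}
\lim_{t\to\infty}\frac{\|u(t)\|_{H^s}}{N_t^s}=\frac1{\sqrt{2s+1}} .
\end{equation}
\end{theorem}

For analytic potentials we obtain the same constant in probability, and the same order almost surely.

\begin{theorem}\label{thm:analytic}
Assume Hypothesis \ref{H} with $\theta=1$. For every $s>0$ and every $u_0\in H^s(\T)$ with $\|u_0\|_{L^2}=1$, both limits of Theorem \ref{thm:main} hold in probability. Moreover there are constants $c_s>0$ such that, almost surely, for all such $s$ and $u_0$,
\[
c_s\le\liminf_{t\to\infty}\frac{\|u(t)\|_{H^s}}{N_t^s}\le\limsup_{t\to\infty}\frac{\|u(t)\|_{H^s}}{N_t^s}\le1 .
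\]
\end{theorem}

The scale $N_t$ is the one predicted by Fermi's golden rule: mass should pass from mode $n$ to mode $n+1$ at a rate of order $S(2n+1)$, and this rate is about $1/t$ when $n=N_t$. The proof has two parts.

We first show that the mass stays below $(1+\ep)N_t$. We construct an almost invariant projection by a variant of Nenciu's adiabatic expansion \cite{Ne1,Ne2}. Its error has size about $\sqrt{S(2n)}$, so integrating the error in time would lose a factor $2$ in $\log t$. We recover this factor by Gaussian integration by parts. What makes this possible is that the Malliavin derivatives of the propagator, of every order, have deterministic bounds which do not depend on time.

We then show that the mass fills all the modes below $(1-\ep)N_t$. By the first part, the propagator up to time $T$ is essentially a matrix of size $T^{o(1)}$, so it carries very little information about the noise in a typical short interval. We deduce that its law is almost invariant under the small rotations that a Cameron--Martin shift in that interval can produce. These rotations generate the special unitary group of the low modes, and the solution therefore behaves as if it had started from a uniformly distributed vector. This use of entropy is borrowed from the theory of random walks on groups \cite{KV,EK,BDKY}.

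The method also applies to pulsed potentials of the type introduced in \cite{Bo2}, which contain only one complex random variable per unit of time:
\begin{equation}\label{eq:pulses}
V(t,x)=\sum_{j\in\Z}\gamma(t-j)\big(g_je^{ix}+\bar g_je^{-ix}\big).
\end{equation}
Here the $g_j$ are independent standard complex Gaussian variables, and $\gamma$ is a smooth real function supported in $(0,1)$.

\begin{theorem}\label{thm:pulses}
Let $V$ be given by \eqref{eq:pulses}. Suppose that for some $\theta\in(0,1)$ and $c,C>0$,
\[
|\hat\gamma(\omega)|\le Ce^{-c|\omega|^\theta}\quad(\omega\in\R),\qquad
|\hat\gamma(2n+1)|\ge ce^{-C|n|^\theta}\quad(n\in\Z).
\]
There are constants $c_s,C_s>0$ such that, almost surely, for every $s>0$ and every $u_0\in H^s(\T)$ with $\|u_0\|_{L^2}=1$, we have for all large $t$
\[
c_s(\log t)^{s/\theta}\le\|u(t)\|_{H^s}\le C_s(\log t)^{s/\theta}.
\]
\end{theorem}

An example is $\gamma(t)=(\gamma_0\gamma_1)(t-\frac12)$, where $\hat\gamma_1(\omega)=e^{-|\omega|^\theta}$ and $\gamma_0\neq0$ is even, is supported in $(-\frac12,\frac12)$, and satisfies $0\le\hat\gamma_0(\omega)\le Ce^{-|\omega|^{\theta'}}$ for some $\theta'\in(\theta,1)$. We do not identify a limiting constant for \eqref{eq:pulses}, and we do not treat stationary potentials with $\theta>1$.

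\smallskip\noindent
\textbf{Notations:} We write $\|\cdot\|$ for the norm of $L^2=L^2(\T,dx/2\pi)$ and for the operator norm, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. We set $e_n=e^{inx}$, $\|u\|_{H^s}^2=\sum(1+n^2)^s|\hat u(n)|^2$ and $H_0=-\partial_x^2$. For real $r\ge0$, $\Pi_r$ is the projection onto $\ch_r=\mathrm{span}\{e_n:|n|\le r\}$, and $\Pi_r^\perp=1-\Pi_r$. The propagator from time $t'$ to time $t$ is $U(t,t')$. For functions of time, $\hat f(\omega)=\int f(t)e^{-i\omega t}dt$ and $D=-i\partial_t$. Constants $c,C>0$ may depend on the equation and on the parameters which have been fixed, but never on $n$, $m$, $j$ or time.

\section{Gaussian calculus for the propagator}

Hypothesis \ref{H} is in force until the end of Section \ref{sec:memory}. Almost surely $\xi$ is smooth, and each of its derivatives is $O(\sqrt{\log(2+|t|)})$. Thus $V(t)$ is a bounded self-adjoint operator depending continuously on $t$, and $U(t,t')$ is well defined and unitary. We shall also use the standard Gaussian bound
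\begin{equation}\label{eq:moments}
\Big\|\sup_{t\in[\tau,\tau+1]}|\xi(t)|\Big\|_{L^p(\PP)}\le C\sqrt p,\qquad p\ge1,\ \tau\in\R .
\end{equation}

\subsection{Malliavin derivatives}
For $g\in L^1(\R;\C^d)$, let $\partial_g$ be the derivative with respect to the path $\xi$ in the direction $g$, extended to complex $g$ by linearity. Set $\|g\|_*=\sum_l\|Q_l\|_\infty\|g_l\|_{L^1}$. Deterministic bounds on the first Malliavin derivative were derived from skew-symmetry in \cite{BOT}, for equations driven by fractional Brownian motion. For \eqref{eq:main} such bounds hold at every order.

\begin{lemma}\label{lem:malliavin}
For all $t,t'\in\R$ we have $\|\partial_{g_1}\cdots\partial_{g_r}U(t,t')\|\le\prod_{i=1}^r\|g_i\|_*$.
\end{lemma}

\begin{proof}
Suppose $t'<t$, the other case being similar, and let $G_i(\tau)=\sum_lg_{i,l}(\tau)Q_l$. By Duhamel's formula, the derivative is $(-i)^r$ times the sum over all permutations $\pi$ of
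\[
\int_{t'<\tau_1<\cdots<\tau_r<t}U(t,\tau_r)G_{\pi(r)}(\tau_r)\cdots U(\tau_2,\tau_1)G_{\pi(1)}(\tau_1)U(\tau_1,t')\,d\tau .
\]
Each propagator has norm one, and the $r!$ simplices fill the cube $[t',t]^r$.
\end{proof}

Let $\zeta_1,\ldots,\zeta_q$ belong to the complexified first chaos of $\xi$, and assume that the functions $g_i(t)=\EE[\zeta_i\xi(t)]$ are integrable. Let $Y$ be a functional of $\xi$ which is bounded together with its derivatives in these directions. Repeated integration by parts gives
\begin{equation}\label{eq:ibp}
\EE[\zeta_1\cdots\zeta_qY]=\sum_{\pi}\ \prod_{\{i,i'\}\in\pi}\EE[\zeta_i\zeta_{i'}]\ \EE\Big[\Big(\prod_{\{i\}\in\pi}\partial_{g_i}\Big)Y\Big].
\end{equation}
The sum runs over the partitions $\pi$ of $\{1,\ldots,q\}$ into pairs and singletons. There are at most $(2\sqrt q)^q$ of them.

\subsection{Frequency bands and small balls}
All the derivatives of $S$ are bounded. Interpolating on unit intervals between $S$ and a derivative of high order, we get $|S^{(r)}|\le Ce^{-(1-\delta)\vp}$ for any fixed $r\ge0$ and $\delta>0$. Since also $S\ge ce^{-(1+\delta)\vp}$ and $\delta$ is arbitrary, the chain rule yields
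\begin{equation}\label{eq:sqrtS}
|(S^{1/2})^{(r)}|\le Ce^{-(1/2-\delta)\vp},\qquad |(S^{-1/2})^{(r)}|\le Ce^{(1/2+\delta)\vp}.
\end{equation}

Fix an even $\rho\in C_c^\infty(-1,1)$ with $\sum_{j\in\Z}\rho(\cdot-j)=1$, and put $\xi^j=\rho(D-j)\xi$. Then $\xi=\sum_j\xi^j$, and the complex conjugate of $\xi^j$ is $\xi^{-j}$.

\begin{lemma}\label{lem:bands}
For every $\delta>0$,
\[
|\EE[\xi_l^j(t)\xi_l(t')]|+|\EE[\xi^j_l(t)\xi_l^{j'}(t')]|\le\frac{Ce^{-(1-\delta)\vp(j)}}{(1+|t-t'|)^2}.
\]
The second covariance vanishes unless $|j+j'|\le1$.
\end{lemma}

\begin{proof}
As functions of $t-t'$, these covariances have Fourier transforms $\rho(\omega-j)S(\omega)$ and $\rho(\omega-j)\rho(\omega+j')S(\omega)$. It suffices to use the bounds on $S$, $S'$ and $S''$.
\end{proof}

\begin{lemma}\label{lem:ball}
For every $k\ge1$ and all large $\ell$, we have $\PP(\sup_{|t|\le\ell}|\xi(t)|\le\ell^{-k})\ge2e^{-\ell^2}$.
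\end{lemma}

\begin{proof}
With probability at least $1/2$, the path lies in the ball of radius $\ell$ of $C^{2k+2}([-\ell,\ell])$. By the entropy estimate of Kolmogorov and Tikhomirov \cite{KT}, applied on each unit interval, this ball is covered by $\exp(C\ell^{3/2})$ balls of radius $\ell^{-k}$ for the supremum norm. One of them has probability at least $\frac12\exp(-C\ell^{3/2})$. By Anderson's inequality \cite{An}, the ball of the same radius centered at $0$ is at least as likely.
\end{proof}

\section{Estimates for the propagator: confinement}\label{sec:confinement}

The aim of this section is to show that crossing the level $n$ takes a time of at least about $e^{\vp(2n)}$.

\begin{proposition}\label{prop:confinement}
Fix $\ep\in(0,1]$ and $k\ge1$. For all large $n$ and all $T\ge3$,
\[
\PP\Big(\sup_{t,t'\in[0,T]}\|\Pi^\perp_{(1+\ep)n}U(t,t')\Pi_n\|>n^{-k}\Big)\le T(\log T)^2e^{-\vp(2n)} .
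\]
\end{proposition}

\subsection{An almost invariant projection}\label{sec:projection}
Fix $\delta\in(0,1/4)$ and $k\ge1$, let $n$ be large, and set
\[
P_0=\Pi_n,\qquad M=\big\lfloor n/\sqrt{\log n}\big\rfloor,\qquad\Omega=2n(1-3\delta).
\]
Let $\ca$ be the Banach algebra of matrices $A=(A_{pq})_{p,q\in\Z}$ with norm
\[
|A|=\sum_{p,q}w_pw_q|A_{pq}|,\qquad w_p=\big(1+\big||p|-n\big|\big)^{k+1}.
\]
This norm dominates the trace norm. The Fourier coefficients of $Q_l$ decay rapidly, so that, uniformly in $n$,
\begin{equation}\label{eq:Q}
|Q_lA|+|AQ_l|\le C|A|,\qquad|[Q_l,P_0]|\le C .
\end{equation}
For the second bound, note that a nonzero entry of $[Q_l,P_0]$ has $w_p,w_q\le(1+|p-q|)^{k+1}$, and that there are at most $2|p-q|$ such entries for each value of $p-q$.

By an \emph{$m$-form} we mean a multilinear map of $m$ paths given by
\begin{equation}\label{eq:form}
A(\zeta^1,\ldots,\zeta^m)(t)=\sum_{l\in\{1,\ldots,d\}^m}\int_{\R^m}\alpha_l(\tau)\prod_{i=1}^m\zeta^i_{l_i}(t+\tau_i)\,\mu(d\tau),
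\end{equation}
where the $\alpha_l$ are bounded $\ca$-valued functions and $\mu$ is a finite positive measure with finite moments. Its \emph{size} is $\sum_l\int|\alpha_l|\,d\mu$. The product of an $m$-form and an $m'$-form is an $(m+m')$-form, and sizes are subadditive and submultiplicative. We abbreviate $A(\xi,\ldots,\xi)(t)$ to $A(t)$.

Let $A^\circ=P_0A(1-P_0)+(1-P_0)AP_0$ denote the off-diagonal part of $A$. Its nonzero entries satisfy $|p^2-q^2|>2n$. Choose a smooth even function $\chi$ which equals $1$ on $[-1+2\delta,1-2\delta]$ and vanishes outside $[-1+\delta,1-\delta]$. For an off-diagonal function $A(t)$, let $\Lambda A$ be obtained by applying to the entry $A_{pq}$ the Fourier multiplier
\[
\frac{\chi(\omega/2n)}{i(\omega+p^2-q^2)} .
\]
For each $r$, the corresponding convolution kernels are bounded by $C_r(1+n|t|)^{-r}$, uniformly in $p$ and $q$. Hence $\Lambda$ multiplies sizes by at most $C/n$. Similarly, $\chi(D/2n)$ multiplies them by at most $C$. By construction,
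\begin{equation}\label{eq:Lambda}
\partial_t\Lambda A+i[H_0,\Lambda A]=\chi(D/2n)A .
\end{equation}
Recalling that $V$ is linear in the path, we define $m$-forms for $m\ge1$ by
\begin{align*}
K_m&=(i[V,P_{m-1}])^\circ,\\
P_m&=-\Lambda K_m+(1-2P_0)\sum_{0<r<m}P_rP_{m-r},\\
E_m&=(1-\chi(D/2n))K_m+(1-2P_0)\sum_{0<r<m}(E_rP_{m-r}+P_{m-r}E_r).
\end{align*}
Finally, we set $P(t)=\sum_{m=0}^MP_m(t)$ and $E(t)=\sum_{m=1}^ME_m(t)$.

A vector $(j_1,\ldots,j_m)\in\Z^m$ is called \emph{heavy} if its positive entries add up to at least $\Omega$, or if its negative entries add up to at most $-\Omega$.

\begin{lemma}\label{lem:forms}
\emph{(i)} For $m\ge1$, the sizes of $P_m$ and $E_m$ are at most $(C/n)^m$ and $n(C/n)^m$.

\smallskip\noindent
\emph{(ii)} We have $\partial_tP+i[H_0+V,P]=E+i[V,P_M]$.

\smallskip\noindent
\emph{(iii)} If $m\le M$ and $(j_1,\ldots,j_m)$ is not heavy, then $E_m(\xi^{j_1},\ldots,\xi^{j_m})=0$.
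\end{lemma}

\begin{proof}
(i) Call the sizes $a_m$ and $b_m$, and put $a_0=1$. By \eqref{eq:Q},
\[
a_m\le\frac{C_0}n\,a_{m-1}+\sum_{0<r<m}a_ra_{m-r},\qquad b_m\le C_0a_{m-1}+2\sum_{0<r<m}b_ra_{m-r}.
\]
Let $y(x)$ be the solution of $y=x+xy+y^2$ which is analytic near $0$ and vanishes there. By induction, $(n/C_0)^ma_m$ and $n^{-1}(n/C_0)^mb_m$ are bounded by the $m$-th Taylor coefficients of $y$ and of $x(1+y)/(1-2y)$. These coefficients grow at most geometrically.

(ii) The forms do not depend on $k$, and (i) holds for every $k$. The commutators $[H_0,P_m]$ are therefore well defined in $\ca$.

We claim that the formal series $\mathbf P=\sum_{m\ge0}z^mP_m(t)$ satisfies $\mathbf P^2=\mathbf P$. Suppose that this holds modulo $z^m$. Let $A=\sum_{r<m}z^rP_r$ and $G_m=\sum_{0<r<m}P_rP_{m-r}$. Then $A^2-A=z^mG_m+O(z^{m+1})$ commutes with $A$, so $G_m$ commutes with $P_0$. Hence $P_m^\circ=-\Lambda K_m$ and $P_m-P_m^\circ=(1-2P_0)G_m$. The general identity
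\begin{equation}\label{eq:diag}
B-P_0B-BP_0=(1-2P_0)(B-B^\circ)
\end{equation}
now gives $P_m=P_0P_m+P_mP_0+G_m$, which is the claim in degree $m$.

Let $\mathbf E=\partial_t\mathbf P+i[H_0+zV,\mathbf P]=\sum_{m\ge1}z^m\tilde E_m$. By \eqref{eq:Lambda}, $\tilde E_m^\circ=(1-\chi(D/2n))K_m$. Leibniz' rule applied to $\mathbf P^2=\mathbf P$ gives $\mathbf E=\mathbf E\mathbf P+\mathbf P\mathbf E$, and then \eqref{eq:diag} gives
\[
\tilde E_m-\tilde E_m^\circ=(1-2P_0)\sum_{0<r<m}(\tilde E_rP_{m-r}+P_{m-r}\tilde E_r).
\]
Thus $\tilde E_m=E_m$ by induction. Summing over $m\le M$ proves (ii).

(iii) If the vector is not heavy, then $|\sum_ij_i|<\Omega$. Each function $t\mapsto\prod_i\xi^{j_i}_{l_i}(t+\tau_i)$ then has its spectrum in $[-\Omega-M,\Omega+M]$, where $\chi(\omega/2n)=1$ for large $n$. So the first term in the definition of $E_m$ vanishes. The other terms vanish by induction, because no subvector is heavy.
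\end{proof}

\subsection{Variance estimate}
We now show that the error $E$ adds up in time like a sum of independent terms. Set
\[
\Phi(t)=U(0,t)P(t)U(t,0),\qquad\eta=e^{-(1-2\delta)\vp(\Omega)}.
\]

\begin{lemma}\label{lem:variance}
For large $n$, all $t\in\R$ and all $h>0$,
\[
\EE\|\Phi'(t)\|^2_{\HS}\le Cn\eta,\qquad\EE\|\Phi(t+h)-\Phi(t)\|_{\HS}^2\le Cn(h\eta+h^2\eta^2).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:forms}, $\Phi'(t)=U(0,t)(E+i[V,P_M])(t)U(t,0)$. H\"older's inequality and \eqref{eq:moments} bound the $L^2(\PP)$ norm of $|[V,P_M]|$ by $n(C\sqrt M/n)^{M+1}\le e^{-cn\sqrt{\log n}}$. This is smaller than $\eta$, since $\theta\le1$. It remains to estimate
\[
\Gamma(t,t')=\EE\tr\big(E(t)^*U(t,t')E(t')U(t',t)\big).
\]

\smallskip\noindent
\textit{Step 1: Integration by parts.}
Consider the contribution of $E_m$ and $E_{m'}$. Use the representation \eqref{eq:form} and decompose each occurrence of $\xi$ into bands. By Lemma \ref{lem:forms}(iii), we have to bound expressions of the form
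\begin{equation}\label{eq:term}
\sum_{j,\,j'\ \mathrm{heavy}}\EE\Big[\prod_{i=1}^m\xi^{j_i}_{l_i}(t+\tau_i)\prod_{i=1}^{m'}\xi^{j'_i}_{l'_i}(t'+\tau'_i)\ Y\Big],
\end{equation}
where $Y=\tr(\alpha^*U(t,t')\alpha'U(t',t))$ and $\alpha,\alpha'\in\ca$ are deterministic. Here we have used that complex conjugation changes $j$ into $-j$, which preserves heaviness.

Apply \eqref{eq:ibp}. By Lemmas \ref{lem:malliavin} and \ref{lem:bands}, the term indexed by a partition $\pi$ is bounded by $|\alpha||\alpha'|$ times one factor $Ce^{-(1-\delta)\vp(r)}$ for each block of $\pi$, where $r$ is the band index of any member of the block. Indeed, the term vanishes unless the two indices $r,r'$ of each pair satisfy $|r+r'|\le1$, and then $|\vp(r)-\vp(r')|\le a$.

\smallskip\noindent
\textit{Step 2: Use of heaviness.}
In a heavy vector, mark all the entries of one strict sign, chosen so that their sum has modulus at least $\Omega$. Two marked entries of the same vector cannot form a pair. Since $\vp$ is subadditive, the product of $e^{-(1-2\delta)\vp(r)}$ over the marked entries $r$ of one vector is at most $\eta$.

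If no pair of $\pi$ joins $j$ to $j'$, all the marked entries lie in distinct blocks, and we can extract a factor $\eta^2$. Otherwise we extract a factor $\eta$ from $j$ alone, and we keep the decay in time of one joining pair. In both cases each block retains a summable factor $Ce^{-\delta\vp(r)}$. After summation over $j$ and $j'$, the contribution of $\pi$ to \eqref{eq:term} is thus at most $C^{m+m'}|\alpha||\alpha'|$ times
\[
\eta^2\qquad\mbox{or}\qquad\eta\,(1+|t+\tau_i-t'-\tau'_{i'}|)^{-2},
\]
where $i$ and $i'$ depend only on $\pi$.

\smallskip\noindent
\textit{Step 3: Summation.}
Counting the partitions and using Lemma \ref{lem:forms}(i), we obtain the total factor
\[
\sum_{1\le m,m'\le M}n^2\big(C\sqrt M/n\big)^{m+m'}\le Cn .
\]
Hence $\Gamma(t,t)\le Cn\eta$, and the integral of $|\Gamma|$ over a square of side $h$ is at most $Cn(h\eta+h^2\eta^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:confinement}]
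We may assume that $Te^{-\vp(2n)}\le1$. Perform the above construction at the level $n'=\lfloor(1+\ep/2)n\rfloor$ instead of $n$. If $\delta$ is small enough, then $\eta\le e^{-(1+\delta)\vp(2n)}$ for large $n$. In particular $T\eta\le1$.

An interval $[0,r]$ with integer $r\le T$ is a disjoint union of dyadic intervals, at most one of each length. On unit intervals we use the bound on $\Phi'$. In this way Lemma \ref{lem:variance} gives
\begin{equation}\label{eq:maximal}
\EE\sup_{0\le t\le T}\|\Phi(t)-\Phi(0)\|^2\le CnT(\log T)^2\eta .
\end{equation}
Next, let $p=n(\log n)^{1/4}$. By Lemma \ref{lem:forms}(i) and \eqref{eq:moments}, the $L^p(\PP)$ norm of $\sup_{t\in[r,r+1]}|P(t)-P_0|$ is at most $\sum_{m=1}^M(C\sqrt{pm}/n)^m$. This is less than $1/e$ for large $n$, because $pM=o(n^2)$. Hence $\sup_{t\le T}|P(t)-P_0|\le1$ outside an event of probability $2Te^{-p}\le T\eta$.

On the complement of this event, the weights $w$ give
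\[
\|\Pi^\perp_{(1+\ep)n}P(t)\|+\|(1-P(t'))\Pi_n\|\le Cn^{-k-1}.
\]
Moreover $\|U(t,t')P(t')-P(t)U(t,t')\|=\|\Phi(t')-\Phi(t)\|$. Consequently
\[
\|\Pi^\perp_{(1+\ep)n}U(t,t')\Pi_n\|\le Cn^{-k-1}+\|\Phi(t')-\Phi(t)\| .
\]
We conclude by \eqref{eq:maximal} and Chebyshev's inequality, the factor $e^{-\delta\vp(2n)}$ absorbing all powers of $n$.
\end{proof}

\section{Estimates for the propagator: loss of memory}\label{sec:memory}

We now compare the solution with the evolution of a uniformly distributed vector. Fix $\ep\in(0,1/5]$, and for a large integer $T$ set
\[
N=\lfloor(1-\ep)N_T\rfloor,\qquad R=(1+3\ep)N_T .
\]
Let $\Sigma$ be the unit sphere of $L^2$, and let $dv$ be the uniform probability measure on $\Sigma\cap\ch_N$.

\begin{proposition}\label{prop:memory}
Let $u_0\in\Sigma$ be a trigonometric polynomial. There is a constant $C$ such that the following holds for all large $T$. If $\ct\subset[T,2T]$ is finite and $\Psi:\Sigma^{\ct}\to[0,1]$ is $1$-Lipschitz for the distance $\max_t\|y_t-y_t'\|$, then
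\[
\EE\,\Psi\big((u(t))_{t\in\ct}\big)\le\sup_{J}\int\Psi\big((J_tv)_{t\in\ct}\big)\,dv+\frac C{(\log T)^2}.
\]
The supremum is taken over all families of linear isometries $J_t:\ch_N\to L^2$ such that $\|\Pi_R^\perp J_t\|\le\ep$.
\end{proposition}

\subsection{Elementary rotations}
Let $\cw$ denote the $L^1$ Wasserstein distance between laws of finite rank operators, for the operator norm, or between laws of vectors. If $\nu$ is the law of $A$, we write $\nu B$ for the law of $AB$. For $-N\le n<N$ and $z\in\{1,i\}$, let
\[
X_{n,z}=z\,e_{n+1}e_n^*+\bar z\,e_ne_{n+1}^* .
\]

\begin{lemma}\label{lem:givens}
Let $\nu$ be the law of a random isometry from $\ch_N$ to $L^2$. For each of the $4N$ operators $X=X_{n,z}$, let $\sigma_X>0$. Then for all unit vectors $v,v'\in\ch_N$,
\[
\cw(\nu v,\nu v')\le12N\sum_X\Big(\frac{2\pi}{\sigma_X}\,\cw(\nu,\nu e^{-i\sigma_XX})+\sigma_X\Big).
\]
\end{lemma}

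\begin{proof}
The function $B\mapsto\cw(\nu,\nu B)$ is subadditive and $1$-Lipschitz on the unitary group of $\ch_N$. The term in parentheses therefore bounds $\cw(\nu,\nu e^{-i\tau X})$ for every $\tau\in[0,2\pi]$. By Euler's decomposition, any element of $SU(2)$ acting on the span of $e_n$ and $e_{n+1}$ is a product of three such exponentials. Using $2N$ elements of this type we can cancel the coordinates of $v$ one at a time and send $v$ to $e_N$. Hence a product of $12N$ exponentials sends $v$ to $v'$.
\end{proof}

\subsection{The entropy argument}

\begin{proof}[Proof of Proposition \ref{prop:memory}]
Choose $\delta>0$ with $20\delta<1-(1-\ep)^\theta$, so that $\delta<1/100$. Choose an integer $k\ge2+2/\theta$, and set
\[
\lambda=\log T,\qquad\ell=\lambda^{1/3},\qquad L=\lfloor T^\delta\rfloor,\qquad\sigma=T^{-1/2+10\delta}.
\]

\smallskip\noindent
\textit{Step 1: Reduction to a finite range of dependence.}
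Write $\xi=\kappa*W$, where $W$ is an $\R^d$-valued white noise and $\hat\kappa=S^{1/2}$. By \eqref{eq:sqrtS}, $\kappa$ is a Schwartz function. Let $\kappa^L$ be $\kappa$ times a smooth cutoff which equals $1$ on $[-L/2,L/2]$ and is supported in $[-L,L]$. Outside an event of probability $T^{-10}$, replacing $\kappa$ by $\kappa^L$ changes $\xi$ by at most $T^{-10}$ in $L^1([0,3T])$, and changes all the propagators on $[0,3T]$ by at most $CT^{-10}$.

We make this replacement for the rest of the proof and keep the notations $\xi$ and $U$. The process is still stationary, and Proposition \ref{prop:confinement} applies up to these errors.

\smallskip\noindent
\textit{Step 2: A block with little influence.}
Consider the blocks $I_b=[10bL,10(b+1)L)$, $b\ge1$, which are contained in $[0,T/2]$. Let $\cg_b$ be generated by $W$ outside the union of the blocks of index at least $b$. Let $\mu_b$ be the law of $U(T,0)\Pi_{2L}$ given $\cg_b$.

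Let $Z$ be the matrix $\Pi_{4L}U(T,0)\Pi_{2L}$ with its entries rounded to $T^{-11}(\Z+i\Z)$. Its Shannon entropy is at most $CL^2\lambda$. Proposition \ref{prop:confinement}, with $n=2L$ and a large exponent, gives $\EE\|U(T,0)\Pi_{2L}-Z\|\le CT^{-10}$.

The conditional entropies $H(Z|\cg_b)$ decrease with $b$, and there are at least $cT/L$ blocks. So there is a deterministic $b$ such that
\[
H(Z|\cg_b)-H(Z|\cg_{b+1})\le CL^3\lambda/T .
\]
The left side is the expected relative entropy of the law of $Z$ given $\cg_{b+1}$ with respect to its law given $\cg_b$. By Pinsker's inequality, the random variable $\Delta(W)=\cw(\mu_{b+1},\mu_b)$ satisfies
\begin{equation}\label{eq:Delta}
\EE\,\Delta(W)\le T^{-1/2+2\delta}.
\end{equation}
We fix this block and the two times $t_0=(10b+3)L$ and $t_1=(10b+7)L$. All the propagators between times in $[0,t_1]$ are $\cg_{b+1}$-measurable.

Consider the event that the noise is very small near $t_0$:
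\[
\cq=\Big\{\int_{t_0-\ell}^{t_0+\ell}|\xi(t)|\,dt\le\lambda^{-k}\Big\}.
\]
It belongs to $\cg_{b+1}$ and is independent of $(\xi(t))_{t\ge t_1}$. By Lemma \ref{lem:ball} and Step 1,
\begin{equation}\label{eq:quiet}
\PP(\cq)\ge e^{-\ell^2}=T^{-o(1)} .
\end{equation}

\smallskip\noindent
\textit{Step 3: Cameron--Martin shifts.}
Fix $\beta$ with $\hat\beta\in C_c^\infty(-1,1)$ and $\hat\beta(0)=1$. Given $X=X_{n,z}$, let $f(t)=z\beta(t)e^{-i(2n+1)t}$. Since $e^{itH_0}e^{ix}e^{-itH_0}e_p=e^{i(2p+1)t}e_{p+1}$, we have
\begin{equation}\label{eq:resonance}
\int_\R e^{itH_0}\big(f(t)e^{ix}+\bar f(t)e^{-ix}\big)e^{-itH_0}\,dt=X .
\end{equation}
The potential in parentheses corresponds to the path $(2\,\mathrm{Re}f,-2\,\mathrm{Im}f,0,\ldots,0)$. Let $h^0$ be obtained by applying $\sigma S^{-1/2}(D)$ to this path.

The Fourier transform of $h^0$ is supported in a subset of $[-2N,2N]$ of measure at most $4$. We have $\vp(2N)\le(1-\ep)^\theta\lambda$. By \eqref{eq:sqrtS} and the choice of $\delta$, each derivative of this Fourier transform is $o(1)$, uniformly in $n$. Hence $\|h^0\|_{L^2}\le1$, and $h^0$ decays faster than any power, uniformly in $n$ and $T$.

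Let $h(t)=h^0(t-t_0)\mathbf 1_{|t-t_0|\le L}$, which is supported in $I_b$. Replacing $W$ by $W+h$ adds to $V$ a potential $V^h$ which vanishes for $|t-t_0|>2L$. Up to an error $O(T^{-10})$ in $L^1_tL^\infty_x$, it equals
\[
\sigma\big(f(t-t_0)e^{ix}+\bar f(t-t_0)e^{-ix}\big).
\]
The new propagator from $0$ to $T$ is $U(T,t_0)\,G\,U(t_0,0)$, where $G$ is the time-ordered exponential of $-iU(t_0,t)V^h(t)U(t,t_0)$.

On $\cq$ we have $\|U(t,t_0)-e^{-i(t-t_0)H_0}\|\le C\lambda^{-k}$ for $|t-t_0|\le\ell$. Furthermore $\int_{|t|>\ell}|\beta|\le C\lambda^{-k}$, and the terms of order at least two in $G$ add up to $O(\sigma^2)$. It follows from \eqref{eq:resonance} that
\begin{equation}\label{eq:G}
\|G-e^{-i\sigma X}\|\le C\sigma\lambda^{-k}\qquad\mbox{on }\cq .
\end{equation}

\smallskip\noindent
\textit{Step 4: Almost invariance.}
The shift does not change $\mu_b$. Therefore
\[
\cw\big(\mu_{b+1}(W),\mu_{b+1}(W+h)\big)\le\Delta(W)+\Delta(W+h).
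\]
Multiply both laws on the right by the contraction $U(0,t_0)\Pi_N$, computed with the unshifted noise. Let $\nu$ be the law of $U(T,t_0)\Pi_N$ given $\cg_{b+1}$. We get
\[
\cw(\nu,\nu e^{-i\sigma X})\le\Delta(W)+\Delta(W+h)+2\|\Pi_{2L}^\perp U(0,t_0)\Pi_N\|+\|G-e^{-i\sigma X}\| .
\]
The third term has expectation $O(T^{-10})$, by Proposition \ref{prop:confinement} with $n=L$. Since $\Delta\le2$ and $\|h\|_{L^2}\le1$, the Cameron--Martin formula and H\"older's inequality give
\[
\EE\,\Delta(W+h)\le C(\EE\,\Delta(W))^{1-\delta}\le CT^{-1/2+3\delta}=C\sigma T^{-7\delta}.
\]
Together with \eqref{eq:Delta}, \eqref{eq:quiet} and \eqref{eq:G}, this shows that $\EE[\cw(\nu,\nu e^{-i\sigma X})\,|\,\cq]\le C\sigma\lambda^{-k}$. By Lemma \ref{lem:givens},
\begin{equation}\label{eq:invariance}
\EE\Big[\sup_{v,v'\in\Sigma\cap\ch_N}\cw(\nu v,\nu v')\,\Big|\,\cq\Big]\le CN^2\lambda^{-k}\le C\lambda^{-2}.
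\end{equation}

\smallskip\noindent
\textit{Step 5: Conclusion.}
Let $v_0=U(t_0,t_1)u_0$, and let $J_t$ be the restriction of $U(t_1+t,t_0)$ to $\ch_N$. Outside an event of probability $T^{-c}$,
\begin{equation}\label{eq:good}
\|\Pi_N^\perp v_0\|\le\lambda^{-2}\qquad\mbox{and}\qquad\|\Pi_R^\perp J_t\|\le\ep\quad(t\in\ct).
\end{equation}
The first bound follows from Proposition \ref{prop:confinement} on an interval of length $4L$ with $n=\lfloor N/2\rfloor$, for which $\vp(2n)\ge\lambda/3$. The second follows from the same proposition on $[0,3T]$ with $n=\lceil(1+\ep)N_T\rceil$. By \eqref{eq:quiet}, the conditional probability given $\cq$ that \eqref{eq:good} fails is at most $T^{-c/2}$.

Define $\psi(y)=\Psi((U(t_1+t,T)y)_{t\in\ct})$. By unitarity this is a $1$-Lipschitz function of $y$. It is $\cg_1$-measurable, since $t_1+t\ge T$. By stationarity, and because $\cq$ is independent of the potential after time $t_1$,
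\[
\EE\,\Psi\big((u(t))_{t\in\ct}\big)=\EE[\psi(U(T,t_1)u_0)\,|\,\cq]=\EE[\psi(U(T,t_0)v_0)\,|\,\cq].
\]
The vector $v_0$ is $\cg_{b+1}$-measurable. When \eqref{eq:good} holds, it is within $2\lambda^{-2}$ of $\Sigma\cap\ch_N$. Conditioning on $\cg_{b+1}$ and using \eqref{eq:invariance}, we may thus replace $v_0$ by an independent vector $v$ with law $dv$, at a cost $C\lambda^{-2}$. Since $\psi(U(T,t_0)v)=\Psi((J_tv)_{t\in\ct})$, the second part of \eqref{eq:good} completes the proof.
\end{proof}

\subsection{Growth of the Sobolev norms}\label{sec:growth}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:analytic}]
Note that $N_t/N_T\to1$ uniformly for $t\in[T/2,2T]$.

\smallskip\noindent
\textit{Step 1: High frequencies.}
Sum the bound of Proposition \ref{prop:confinement} over $n\ge(1+\ep)N_T$, and then over $T=2^j$. The sum is finite. By the Borel--Cantelli lemma, almost surely for all large $t$, all $n\ge(1+2\ep)N_t$ and all $u_0\in\Sigma$,
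\[
\|\Pi^\perp_{(1+\ep)n}u(t)\|\le\|\Pi_n^\perp u_0\|+n^{-k}.
\]
Take $k>s$, square, multiply by $n^{2s-1}$ and sum over $n$. This gives
\begin{equation}\label{eq:tail}
\|\Pi^\perp_{(1+5\ep)N_t}u(t)\|_{H^s}\le C\|u_0\|_{H^s}.
\end{equation}
Countably many values of $\ep$ and $k$ suffice. Hence, almost surely, for all $s>0$ and $u_0\in H^s\cap\Sigma$, we have $\limsup N_t^{-s}\|u(t)\|_{H^s}\le1$ and
\[
N_t^{-2s}\|u(t)\|^2_{H^s}=\int\min(|y|,2)^{2s}\,m_t(dy)+o(1).
\]
So \eqref{eq:law} follows from the convergence of $m_t$.

Changing $u_0$ into $u_0'$ changes $m_t$ by at most $2\|u_0-u_0'\|$ in total variation, for all $t$. In the remaining steps it is therefore enough to treat one trigonometric polynomial $u_0$ at a time, taken from a countable dense subset of $\Sigma$.

\smallskip\noindent
\textit{Step 2: Equidistribution.}
Let $g:\R\to[-1,1]$ be Lipschitz, let $\bar g=\frac12\int_{-1}^1g$, and let $B$ be the operator $e_n\mapsto g(n/N_T)e_n$. If $J_t$ is as in Proposition \ref{prop:memory}, then $J_tJ_t^*$ is a projection of rank $2N+1$, and $\tr(\Pi_RJ_tJ_t^*)\ge(1-\ep^2)(2N+1)$. Hence $\|J_tJ_t^*-\Pi_R\|_{\HS}^2\le C\ep N$. This difference has rank $O(N)$, so its trace norm is at most $C\sqrt\ep N$. For large $T$ we deduce that
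\[
\Big|\int\langle J_tv,BJ_tv\rangle\,dv-\bar g\Big|=\Big|\frac{\tr(BJ_tJ_t^*)}{2N+1}-\bar g\Big|\le C_1\sqrt\ep,
\]
with an absolute constant $C_1$. By concentration of measure on the sphere \cite{Le}, the quantity $\langle J_tv,BJ_tv\rangle$ is within $\sqrt\ep$ of its mean outside a set of measure $Ce^{-c\ep N}$. Apply Proposition \ref{prop:memory} to
\[
\Psi(y)=\tfrac12\max_{t\in\ct}\big(|\langle y_t,By_t\rangle-\bar g|-(C_1+1)\sqrt\ep\big)_+ .
\]
Markov's inequality gives
\begin{equation}\label{eq:final}
\PP\Big(\max_{t\in\ct}|\langle u(t),Bu(t)\rangle-\bar g|>(C_1+2)\sqrt\ep\Big)\le C|\ct|e^{-c\ep N}+\frac{C}{(\log T)^{2}}.
\end{equation}
When $\ct$ is a single point, this proves that $m_t$ converges in probability for every $\theta\le1$.

Suppose that $\theta<1$, and take $\ct=[T,2T]\cap T^{-1}\Z$. Since $N/\log T\to\infty$, the right side of \eqref{eq:final} is summable along $T=2^j$. Moreover $B$ commutes with $H_0$, so the derivative of $\langle u(t),Bu(t)\rangle$ is bounded by $2\|V(t)\|=O(\sqrt{\log t})$. The estimate thus extends from $\ct$ to all of $[T,2T]$. Letting $\ep\to0$, we get $\int g\,dm_t\to\bar g$ almost surely. Using countably many functions $g$ proves Theorem \ref{thm:main}.

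\smallskip\noindent
\textit{Step 3: The almost sure lower bound for $\theta=1$.}
Take $\ep=1/5$ and $\ct=[T,2T]\cap T^{-1}\Z$. For any isometry $J_t$, the kernel of $\Pi_{N/2}J_t$ contains a subspace of dimension $N$. The norm $\|\Pi^\perp_{N/2}J_tv\|$ is at least the norm of the projection of $v$ on this subspace, whose square has the law $\mathrm{Beta}(N,N+1)$. Therefore $\|\Pi^\perp_{N/2}J_tv\|\le r$ on a set of measure at most $(2r)^{2N}$. Since $N\ge c\log T$, we can fix $r\in(0,1)$ so that this is at most $T^{-3}$.

Apply Proposition \ref{prop:memory} to $\Psi(y)=\max_t(r-\|\Pi^\perp_{N/2}y_t\|)_+$, and argue as in Step 2. We find that almost surely
\[
\liminf_{t\to\infty}\|\Pi^\perp_{N_t/4}u(t)\|\ge r/2 .
\]
This proves Theorem \ref{thm:analytic} with $c_s=4^{-s}r/2$.
\end{proof}

\section{Extension to pulsed potentials}

The potential \eqref{eq:pulses} has the form \eqref{eq:main} with a Gaussian process $\xi$ which satisfies \eqref{eq:moments}. Its law is invariant only under integer shifts, and the resonant Cameron--Martin shifts used above are not available. We replace them by sequences of small pulses.

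\begin{proof}[Proof of Theorem \ref{thm:pulses}]
\textit{Step 1: Confinement.}
The construction of Section \ref{sec:projection} is unchanged. The function $\gamma^j=\rho(D-j)\gamma$ has its spectrum in an interval of length $2$, so that
\[
\EE|\xi^j(t)|^2\le C\sum_{r\in\Z}|\gamma^j(t-r)|^2=C\|\gamma^j\|_{L^2}^2\le Ce^{-c|j|^\theta}.
\]
Lemma \ref{lem:forms}, H\"older's inequality and the subadditivity of $|j|^\theta$ bound the $L^2(\PP)$ norm of $|E_m(t)|$ by $n(C\sqrt m/n)^me^{-cn^\theta}$. Hence $\EE\|\Phi'(t)\|\le Ce^{-cn^\theta}$, and
\[
\EE\sup_{0\le t\le T}\|\Phi(t)-\Phi(0)\|\le CTe^{-cn^\theta}.
\]
Using this in place of \eqref{eq:maximal}, we obtain Proposition \ref{prop:confinement} with $\vp(\omega)=a|\omega|^\theta$ for some small $a>0$. Step 1 of Section \ref{sec:growth} then gives the upper bound.

\smallskip\noindent
\textit{Step 2: Entropy.}
Let $T$ be a large integer, $\delta=1/100$ and $L=\lfloor T^\delta\rfloor$. Write $U_g$ for the propagator over one unit of time with amplitude $g$, and $\nu_m$ for the law of $U(T,m)$. The law of $U(T,0)\Pi_{2L}$ given $g_0,\ldots,g_{m-1}$ is $\mu_m=\nu_mU(m,0)\Pi_{2L}$.

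As in the proof of \eqref{eq:Delta}, there is a run of integers $m_0\le m<m_0+L$ in $[0,T/2]$ over which the conditional entropy of $Z$ drops by at most $CL^3T^{-1}\log T$. For each $m$ in this run, $\EE\,\cw(\mu_{m+1},\mu_m)\le T^{-1/2+2\delta}$. Multiplying on the right by $U(0,m)\Pi_L$ and using Step 1, we get
\[
\EE\,\cw(\nu_{m+1}U_{g_m}\Pi_L,\nu_m\Pi_L)\le CT^{-1/2+2\delta}.
\]
The quantity under the expectation is a bounded Lipschitz function of $g_m\in\C$. If it takes the value $x$ somewhere in the unit disc, its Gaussian mean is at least $cx^3$. Thus
\begin{equation}\label{eq:letter}
\cw(\nu_{m+1}U_g\Pi_L,\nu_m\Pi_L)\le T^{-1/7}\qquad\mbox{for all }|g|\le1 .
\end{equation}

\smallskip\noindent
\textit{Step 3: Sequences of small pulses.}
Let $\sigma=T^{-1/14}$ and $N=\lfloor c_0(\log T)^{1/\theta}\rfloor$, where $c_0$ is so small that $|\hat\gamma(2n+1)|\ge T^{-\delta}$ for $|n|\le N$. Fix $\beta\in C_c^\infty(0,1)$ with integral $1$. Given $X=X_{n,z}$, choose $\zeta$ of modulus one with $\zeta\hat\gamma(-2n-1)=z|\hat\gamma(2n+1)|$, and consider the amplitudes
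\[
q_j=\sigma\zeta L^{-1}\beta(j/L)e^{-i(2n+1)j},\qquad0\le j<L .
\]
Their moduli add up to $O(\sigma)$. By Duhamel's formula, each partial product $U_{q_j}\cdots U_{q_0}$ maps $\ch_N$ into $\ch_{N+1}$ up to an error $O(\sigma^2)$. The full product is $e^{-iLH_0}(1-i\sigma Y)+O(\sigma^2)$, where $Y$ is the self-adjoint tridiagonal matrix with zero diagonal and
\[
Y_{p+1,p}=\zeta\,\hat\gamma(-2p-1)\,\frac1L\sum_j\beta(j/L)e^{2i(p-n)j}.
\]
By Mahler's theorem \cite{Ma}, $\pi$ has a finite irrationality measure. So for $p\ne n$ and $|p|\le N+1$, the distance from $2(p-n)$ to $2\pi\Z$ is at least $N^{-C}$. Poisson summation then gives $Y\Pi_N=|\hat\gamma(2n+1)|X+O(T^{-10})$.

Apply \eqref{eq:letter} $L$ times with the amplitudes $q_j$, and $L$ times with zero amplitudes. In both cases we compare with the same law $\nu_{m_0}\Pi_N$. Setting $\nu=\nu_{m_0+L}e^{-iLH_0}\Pi_N$ and $\sigma_X=\sigma|\hat\gamma(2n+1)|$, we obtain
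\[
\cw(\nu,\nu e^{-i\sigma_XX})\le CL(T^{-1/7}+\sigma^2)\le C\sigma_XT^{-1/14+2\delta}.
\]
By Lemma \ref{lem:givens}, $\cw(\nu v,\nu v')\le T^{-c}$ for all unit vectors $v,v'\in\ch_N$.

\smallskip\noindent
\textit{Step 4: Conclusion.}
Let $t_1=m_0+L$, and let $u_0\in\Sigma\cap\ch_N$. The process $u$ has the same law as $U(t_1+\cdot,t_1)u_0$. The vector $U(T,t_1)u_0$ has law $\nu e^{iLH_0}u_0$, and it is independent of the evolution after time $T$. Step 3 therefore gives the inequality of Proposition \ref{prop:memory} for the present value of $N$, with the supremum taken over all families of isometries. This inequality and the bound $N\ge c\log T$ are all that Step 3 of Section \ref{sec:growth} requires. That step yields the lower bound.
\end{proof}

\end{document}
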